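\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\opIm}{\mathrm{Im}}

\title[A Delaunay theorem for capillary surfaces]{A Delaunay theorem for capillary surfaces\\ in a half-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every properly embedded strip of non-zero constant mean curvature in a half-space of $\R^3$, meeting the boundary plane at a constant angle, is periodic and belongs to an explicit one-parameter family issuing from the circular cylinder. The proof uses Sklyanin's $K$-matrix to turn embeddedness into a bound on the degree of a polynomial Killing field.
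\end{abstract}
\maketitle

\section{Capillary surfaces and the sinh-Gordon equation}

Let $\R^3_+:=\{x_3\geq0\}$ and call $\Pi:=\{x_3=0\}$ the {\sl wall}. By a {\sl capillary surface} we mean a smooth, connected, properly embedded surface $\Sigma\subseteq\R^3_+$ with $\partial\Sigma=\Sigma\cap\Pi$, which has non-zero constant mean curvature (CMC) and meets $\Pi$ at a constant angle. After a dilation, we may choose the unit normal $N$ so that the eigenvalues of $dN$ add up to $2$. The {\sl contact angle} $\theta\in(0,\pi)$ is then defined by $N_3=\cos\theta$ along $\partial\Sigma$.

These surfaces describe liquid at rest on a flat plate in the absence of gravity. Wente showed in \cite{Wente} that the compact ones are spherical caps. The simplest non-compact example is the part of a horizontal circular cylinder lying above $\Pi$. We call any capillary surface homeomorphic to $\R\times[0,1]$ a {\sl ridge}. The aim of this paper is to find all ridges.

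The problem is related to integrable systems as follows. Suppose that a ridge can be parametrised by $\R\times[-T,T]$ with metric and principal curvatures
\begin{equation}\label{Forms}
e^{2\omega}(dx^2+dy^2),\qquad \kappa_x=1-e^{-2\omega},\qquad \kappa_y=1+e^{-2\omega},
\end{equation}
the coordinate lines being lines of curvature. The Gauss equation is then the elliptic sinh-Gordon equation, and the capillary condition becomes a boundary condition for it:
\begin{equation}\label{SG}
\Delta\omega+2\sinh(2\omega)=0,\qquad \omega_y=\pm2\cot\theta\,\sinh\omega\ \text{ along }y=\pm T.
\end{equation}
This is a Durham condition $\omega_y=Ae^\omega+Be^{-\omega}$ (see \cite{Corrigan}) with $A=-B$. Kilian--Smith proved in \cite{KS} that every periodic solution with Durham boundary conditions is of finite type, that is, admits a polynomial Killing field. Their proof combines the $K$-matrix of Sklyanin \cite{Sklyanin} with the method of Pinkall--Sterling \cite{PS}, and the theory has been developed further in \cite{Kilian,Smith}. The finite-type property, however, says nothing about the degree of the Killing field. To classify embedded surfaces, one has to bound this degree.

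\section{Embeddedness and uniqueness}

For surfaces without boundary, the model result is due to Meeks \cite{Meeks} and Korevaar--Kusner--Solomon \cite{KKS}: every properly embedded annulus of non-zero constant mean curvature in $\R^3$ is a Delaunay unduloid or a cylinder. Reflecting in the wall, this classifies the ridges with $\theta=\pi/2$. Their proof ends by finding a plane of symmetry in every direction orthogonal to an axis. When $\theta\neq\pi/2$, only one of these planes survives, and the cylinder is the only ridge with a continuous symmetry. Reflection arguments alone therefore cannot identify the solutions.

The same difficulty arises for annuli in a ball, which were the motivation for \cite{KS}. Embedded, non-rotational examples were constructed there by Fern\'andez--Hauswirth--Mira \cite{FHM} and Cerezo--Fern\'andez--Mira \cite{CFM1}, whilst Parise--Zhu \cite{PZ} have proven uniqueness in the free boundary minimal case.

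The work closest to ours concerns Serrin's overdetermined problem for the linear equation $\Delta u+2=0$ in the plane, which is the formal limit of the capillary problem as $\theta\to0$. Cerezo--Fern\'andez--Mira \cite{CFM2} showed that periodic Serrin bands are of finite type and constructed a family of them running from the flat band to a chain of discs. Hauswirth--Mira \cite{HM} then proved that all Serrin bands are unduloidal. Their proof uses isospectral deformations, as do the uniqueness theorems \cite{MPR,HKS} for minimal surfaces. We treat the non-linear geometric problem, for every contact angle, by a different method which does not deform the surface.

\section{The classification of ridges}

We first describe the examples. They are pieces of the CMC surfaces with planar lines of curvature found by Abresch in \cite{Abresch}. Given real constants $P$ and $M$, consider solutions $a(x)$ and $b(y)$ of
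\begin{equation}\label{ab}
\begin{gathered}
a''=2Ma^3-(4+P+M)a,\qquad a'^2=(1-a^2)(P-Ma^2)-4a^2,\qquad |a|<1,\\
b''=(P+M)b-2Pb^3,\qquad b(0)=1,\qquad b'(0)=0,
\end{gathered}
\end{equation}
and define $\omega$ by
\begin{equation}\label{Product}
\tanh(\omega/2)=a(x)b(y).
\end{equation}
When $P>0$, the function $a$ is periodic and is unique up to translation. In this case we also use the parameters $l>0$ and $k$ determined by
\begin{equation}\label{kl}
P+M=\frac{2k}{l}-4,\qquad PM=\frac{k^2-4l}{l^2},\qquad (P-M)^2=\frac{16(1-k+l)}{l}.
\end{equation}
For $\theta\neq\pi/2$, let $\theta':=\min(\theta,\pi-\theta)$ and consider the equation
\begin{equation}\label{Closing}
I(k,l):=\int_{\theta'}^{\pi/2}\frac{\sin^2t\,dt}{\sqrt{\sin^4t-k\sin^2t+l}}=\frac\pi2,
\end{equation}
where the radicand is required to be positive on $[\theta',\pi/2]$. For $\theta=\pi/2$, replace this equation by $k=1+l$.

We will see in Lemma \ref{Parameters} that each $l>0$ determines a unique $k$. It therefore determines a unique pair $(P,M)$ for which $M-P$ has the sign of $\cos\theta$. We will also see that $P>0$ exactly when $l$ is less than an explicit number $l_0(\theta)$. For such $l$, define $T>0$ by
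\begin{equation}\label{Width}
\int_0^T\frac{4b^2}{4b^2+b'^2}\,dy=\frac{\pi\sqrt l}{4},
\end{equation}
and let $\Sigma(\theta,l)$ be the immersed strip $\R\times[-T,T]\to\R^3$ determined by \eqref{Forms} and \eqref{Product}. The surfaces $\Sigma(\pi/2,l)$ are the halves of Delaunay's unduloids.

Our main result is
\begin{theorem}\label{Main}
Every ridge with contact angle $\theta\in(0,\pi)$ is either part of a circular cylinder or congruent to $\Sigma(\theta,l)$ for exactly one $l\in(0,l_0(\theta))$. In particular, it is periodic, it is symmetric about a vertical plane parallel to its period, and one of its families of lines of curvature is planar.

Conversely, $\Sigma(\theta,l)$ is a ridge for every $l\in(0,l_0(\theta))$ when $\theta\leq\pi/2$, and for every $l$ sufficiently close to $l_0(\theta)$ when $\theta>\pi/2$.
\end{theorem}

No periodicity, boundedness, symmetry or curvature bound is assumed. Let $e_x$ and $e_y$ denote the unit vectors along the coordinate lines. We say that a solution $\omega$ of \eqref{SG} is {\sl graphical} if it is bounded and even in $y$, and if the corresponding immersion can be positioned so that
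\begin{gather*}
e_y=e_2\ \text{ along }y=0,\qquad \cos\theta\,N-\sin\theta\,e_y=e_3\ \text{ along }y=T,\\
N_2>0\ \text{ for }0<y\leq T.
\end{gather*}
In Sections \ref{Ends}--\ref{Factor}, we show that every ridge arises from a graphical solution. This part adapts the methods of \cite{Meeks,KKS} to surfaces with boundary. The main new step is
\begin{theorem}\label{Analytic}
Every graphical solution of \eqref{SG} either vanishes identically or is of the form \eqref{Product}, where $a$ and $b$ satisfy \eqref{ab} for some real $P$ and $M$.
\end{theorem}

Sklyanin's construction provides a Killing field which is an entire function of the spectral parameter. We use the positivity of $N_2$ to find a sequence of real zeros of this field. The sequence is so dense that, by Jensen's formula, the quotient of the field by the corresponding product is a polynomial of the lowest non-trivial degree.

\medskip
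\noindent{\bf Remark:} Theorem \ref{Analytic} is proven in Section \ref{Killing} and Theorem \ref{Main} in Section \ref{Ridges}. For $\theta>\pi/2$, we do not determine the exact set of $l$ for which the explicit surface $\Sigma(\theta,l)$ is embedded. Nor do we treat the ball, where the plane of symmetry used here cannot be obtained by moving planes.

\section{The ends}\label{Ends}

In this section and the next two, $\Sigma$ is a ridge. It is real analytic up to its boundary. Let $X$ denote its position vector, $\II$ its second fundamental form, and $\nu$ its outward conormal. The boundary is a line of curvature, and $\nu_3=-\sin\theta$ along it. By a {\sl Jacobi field} we mean a solution of
\begin{equation}\label{Jacobi}
\Delta_\Sigma f+|\II|^2f=0\ \text{ over }\Sigma,\qquad \partial_\nu f=\cot\theta\,\II(\nu,\nu)f\ \text{ along }\partial\Sigma.
\end{equation}
The normal component of any infinitesimal isometry preserving $\Pi$ is a Jacobi field.

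We use Alexandrov's reflection principle \cite{Alexandrov} in the form given by Wente in \cite{Wente}, which includes points of contact on the wall. Let $W$ be a region bounded by $\Sigma$ and let $\cP$ be a vertical plane. Suppose that reflection in $\cP$ sends the part of $W$ on one side of $\cP$ into $\overline W$. Suppose also that either the reflected part of $\Sigma$ touches $\Sigma$ away from $\cP$, or $\Sigma$ is orthogonal to $\cP$ at some point. Then $\Sigma$ is symmetric about $\cP$. The inclusion is only needed near the line orthogonal to $\cP$ through the point in question.

We also use the usual calibration bound. The unit normal of a CMC graph, extended by translation, has divergence $\pm2$. Apply the divergence theorem to the part of a convex set $B\subseteq\R^3_+$ lying under the graph. If this part is bounded only by the graph and $\partial B$, then
\begin{equation}\label{Calibration}
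\Area(\text{graph}\cap B)\leq2\,\mathrm{Vol}(B)+\Area(\partial B).
\end{equation}

\begin{lemma}\label{Height}
There exists $h=h(\theta)$ with the following property. Let $\Sigma'$ be a bounded component of $\Sigma\setminus\cP$, where either $\cP$ is a vertical plane, or $\cP$ is a horizontal plane above $\Pi$ and $\Sigma'$ lies above $\cP$. Then $\Sigma'$ lies within distance $h$ of $\cP$.
\end{lemma}

\begin{proof}
Let $p\in\Sigma'$ be furthest from $\cP$, at distance $d$. Reflect $\Sigma'$ in planes parallel to $\cP$. The process cannot stop before distance $d/2$, since $\Sigma$ would then be compact. The part of $\Sigma'$ beyond this distance is thus a graph, and it carries a positive Jacobi field. For $r<d/2$, let $A(r):=\Area(\Sigma'\cap B_r(p))$. By \eqref{Calibration}, $A(r)\leq cr^3$ for $r\geq1$.

For a compactly supported function $\eta\geq0$, the divergence theorem applied to the tangential part of $\eta e_3$ yields
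$$\sin\theta\int_{\partial\Sigma}\eta\leq\int_\Sigma(|\nabla\eta|+2\eta).$$
The Michael--Simon inequality \cite{MS} therefore holds without its boundary term. It gives $A^{1/2}\leq c(A'+A)$, and so $A(1)$ is bounded below in terms of $\theta$.

As in \cite{HS}, we now use the function $\varphi:=1-\cos\theta\,N_3$. It lies between $1-|\cos\theta|$ and $2$, it satisfies the boundary condition in \eqref{Jacobi}, and $\Delta_\Sigma\varphi+|\II|^2\varphi=|\II|^2\geq2$. The graph is stable, as it carries a positive Jacobi field. Testing the stability inequality with $\eta\varphi$ yields
$$2\int\eta^2\varphi\leq\int\varphi^2|\nabla\eta|^2.$$
Consequently there exists $L=L(\theta)$ such that $A(r+L)\geq2A(r)$ whenever $r+L<d/2$. Comparing this exponential growth with the cubic bound, we obtain a bound for $d$.
\end{proof}

A compact arc joining the two boundary curves divides $\Sigma$ into two {\sl ends}. By a {\sl ray} we mean a proper path $[0,\infty)\to\Sigma$. Semi-analytic sets are locally finite, so every unbounded component of the intersection of an end with an open half-space contains a ray. The next lemma and its proof are those of Meeks' plane separation lemma \cite{Meeks}.

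\begin{lemma}\label{Separation}
An end of $\Sigma$ cannot contain rays on both sides of a closed slab of width greater than $2$.
\end{lemma}

\begin{proof}
Suppose that it does. Push the two rays into the interior of $\Sigma$ and join them to form a properly embedded line $\gamma$. This line bounds a closed half-plane $E\subseteq\Sigma\setminus\partial\Sigma$. Choose a circle in the middle plane of the slab, so large that the solid torus $Z$ of radius $1+\epsilon$ about it misses $\gamma$ and links $\gamma$ once. We may suppose that the circle and $\partial Z$ are transverse to $E$.

The circle meets $E$ an odd number of times, and so the same holds for some component $E'$ of $E\cap Z$. Loops in $E'$ bound discs in $E$ which miss $\gamma$, so they are contractible in $Z$. Thus $E'$ lifts to a compact surface which separates the two ends of the universal cover of $Z$. Slide a unit sphere along this cover, starting from the end on the mean convex side of the lift. At the first contact, the maximum principle shows that $\Sigma$ is contained in a sphere, which is absurd.
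\end{proof}

\begin{lemma}\label{Bounded}
After a rotation about the $x_3$-axis, $x_2$ and $x_3$ are bounded over $\Sigma$, and $x_1$ tends to $+\infty$ along one end and to $-\infty$ along the other.
\end{lemma}

\begin{proof}
Let $E$ be an end, and choose $R>3$ such that the arc cutting off $E$ lies in $B_R(0)$. Since $E$ contains a ray in $\{x_3<1\}$, Lemma \ref{Separation} shows that all components of $E\cap\{x_3>R\}$ are bounded. Hence $x_3\leq R+h$ over $E$.

Let $v$ be a limit of $p_n/|p_n|$ for some divergent sequence in $E$. This vector is horizontal. Let $e$ be a horizontal unit vector with $\langle e,v\rangle>0$. By Lemma \ref{Height}, $E\cap\{\langle X,e\rangle>R\}$ has an unbounded component. By Lemma \ref{Separation}, all components of $E\cap\{\langle X,e\rangle<-R\}$ are then bounded, so that $\langle X,e\rangle\geq-R-h$ over $E$. By continuity, this also holds when $\langle e,v\rangle=0$. Thus $E$ lies within bounded distance of the half-line spanned by $v$.

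Let $v_1$ and $v_2$ be the vectors associated to the two ends. One component $D$ of $\R^3_+\setminus\Sigma$ lies within bounded distance of the two half-lines. If $v_1\neq-v_2$, we can choose a horizontal $e$, parallel to neither vector, with $\langle e,v_1\rangle,\langle e,v_2\rangle<0$. Then $\Sigma\cap\{\langle X,e\rangle\geq t\}$ is compact for all $t$, and we may reflect in planes orthogonal to $e$. The process never stops, because $\Sigma$ is not compact. It follows that $\overline D$ contains a half-line in the direction $-e$, which is absurd.
\end{proof}

\section{The plane of symmetry}\label{Symmetry}

We continue to denote by $D$ the component of $\R^3_+\setminus\Sigma$ over which $x_2$ and $x_3$ are bounded. The following proof uses the tilting argument of \cite{KKS}.

\begin{lemma}\label{Mirror}
After a translation, $\Sigma$ is symmetric about $\{x_2=0\}$ and meets this plane in a single line $\Gamma$, which is disjoint from $\partial\Sigma$. Each half of $\Sigma$ is a graph in the direction of $e_2$. The function $N_2$ vanishes only along $\Gamma$, where its gradient is non-zero.
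\end{lemma}

\begin{proof}
Let $e$ be a horizontal unit vector not parallel to $e_1$, and let $L$ be a line parallel to $e$ which meets $\Sigma$. Let $t_1\geq t_2$ be the two largest values of $\langle X,e\rangle$ over $L\cap\Sigma$, where we set $t_2:=t_1$ if $L$ is tangent to $\Sigma$ at the point where $t_1$ is attained. Define $m(L):=(t_1+t_2)/2$. This function is upper semi-continuous in $L$, also when $e$ varies.

If $m(L)\leq t$, then reflection in $\{\langle X,e\rangle=t\}$ sends the part of $L\cap\overline D$ beyond this plane into $\overline D$. Thus, if $m$ has a local maximum amongst the lines parallel to $e$, then $\Sigma$ has a plane of symmetry orthogonal to $e$.

Let $t_0$ be the maximum of $m$ over the lines parallel to $e_2$ in the plane $\{x_1=0\}$. For small $\epsilon>0$, consider the lines parallel to $(-\sin\epsilon,\cos\epsilon,0)$ in the region where $\xi:=x_1\cos\epsilon+x_2\sin\epsilon\geq0$. Over these lines, $m\to-\infty$ as $\xi\to\infty$, so $m$ attains its maximum. By Lemma \ref{Bounded}, $\Sigma$ has no plane of symmetry orthogonal to these lines. The maximum is therefore attained where $\xi=0$, and it is at most $t_0+o(1)$ as $\epsilon\to0$.

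Passing to the limit, we see that, for all $t\geq t_0$, reflection in $\{x_2=t\}$ sends $\overline D\cap\{x_2>t,\ x_1>0\}$ into $\overline D$. The same holds over $\{x_1<0\}$ by the same argument, and over $\{x_1=0\}$ by the definition of $t_0$. The reflection principle, applied along a line where $t_0$ is attained, now shows that $\Sigma$ is symmetric about $\{x_2=t_0\}$. We may suppose that $t_0=0$.

This symmetry preserves each end of the strip $\Sigma$ and reverses its orientation. It therefore exchanges the two boundary curves and fixes a single line $\Gamma$. By the above inclusions, every line parallel to $e_2$ meets $\overline D$ in an interval, so that $N_2$ does not change sign over either half of $\Sigma$. Since $N_2$ is a non-trivial Jacobi field, the result follows by the strong maximum principle and Hopf's lemma.
\end{proof}

In particular, each boundary curve is a bounded graph over the $x_1$-axis. By \eqref{Calibration}, uniformly in $p$, $r$ and $t$,
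\begin{equation}\label{AreaBounds}
\Area(\Sigma\cap B_r(p))\leq c(r^2+r^3),\qquad \Area(\Sigma\cap\{|x_1-t|\leq1\})\leq c.
\end{equation}

\section{The conformal factor}\label{Factor}

Let $J_0:=x_1N_2-x_2N_1$ be the Jacobi field of rotations about the $x_3$-axis. The $1$-form $N_2*dJ_0-J_0*dN_2$ is closed and vanishes along $\partial\Sigma$. Its integral $\mathcal F$ along a path joining the two boundary curves is therefore independent of the path.

\begin{lemma}\label{Flux}
$\mathcal F\neq0$.
\end{lemma}

\begin{proof}
The function $j:=J_0/N_2$ is smooth over $\Sigma$. It satisfies $\mathrm{div}(N_2^2\nabla j)=0$ with Neumann boundary conditions. Let
$$E(R):=\int_{|x_1|\leq R}N_2^2|\nabla j|^2.$$
Since $J_0$ grows at most linearly, Caccioppoli's inequality and \eqref{AreaBounds} yield $E(R)\leq cR$ for $R\geq1$.

Suppose that $\mathcal F=0$. When integrating $E(R)$ by parts, we may then replace $j$ by $j\mp R$ along $\{x_1=\pm R\}$. There, $|N_2(j\mp R)|=|x_2N_1|$ is bounded, so that
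$$E(R)\leq c\int_{|x_1|=R}|N_2\nabla j|.$$
Integrating over $R\in[n,n+1]$ and using \eqref{AreaBounds} again, we obtain $E(n)^2\leq c(E(n+1)-E(n))$. Thus $E$ either grows exponentially or vanishes, and the former has been excluded. Hence $j$ is constant, and $\Sigma$ is invariant under rotations about a vertical line. This contradicts Lemma \ref{Bounded}.
\end{proof}

\begin{lemma}\label{Curvature}
$|\II|$ is bounded over $\Sigma$.
\end{lemma}

\begin{proof}
Otherwise, there exist points $p_n$ with $\lambda_n:=|\II|(p_n)\to\infty$ such that $|\II|\leq2\lambda_n$ over the intrinsic ball of radius $n/\lambda_n$ about $p_n$. Dilating by $\lambda_n$, we obtain in the limit a complete, non-flat minimal surface $\Sigma_\infty$, possibly with boundary. By \eqref{AreaBounds}, it has quadratic area growth. After passing to a subsequence, one of three cases occurs.

Suppose first that the rescaled distance from $p_n$ to $\Gamma$ tends to infinity. The Gauss map of $\Sigma_\infty$ then takes values in a closed hemisphere bounded by $\{N_2=0\}$. It sends $\partial\Sigma_\infty$ into the circle $\{N_3=\cos\theta\}$, and reflection in this circle preserves the hemisphere. It thus extends to a bounded holomorphic or antiholomorphic function over the double of $\Sigma_\infty$. This double is parabolic, so $\Sigma_\infty$ is flat, which is absurd.

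Suppose next that the rescaled distances to $\Gamma$ and to $\partial\Sigma$ are both bounded. By symmetry, the two boundary curves are joined by a path of length $O(1/\lambda_n)$ along which $|\II|\leq2\lambda_n$. Subtracting $x_1(p_n)N_2$ from $J_0$ does not change $\mathcal F$, and afterwards $J_0=O(1/\lambda_n)$ and $\nabla J_0=O(1)$ along the path. Hence $\mathcal F=O(1/\lambda_n)$, contradicting Lemma \ref{Flux}.

In the remaining case, $\Sigma_\infty$ has no boundary. It is properly embedded, and the convergence has multiplicity one because each half of $\Sigma$ is a graph. It therefore has genus zero. By \cite{MPR}, a properly embedded minimal surface of genus zero in $\R^3$ is a plane, a helicoid, a catenoid or a Riemann example. Having quadratic area growth and not being flat, $\Sigma_\infty$ is a catenoid. Its waist yields loops $\gamma_n\subseteq\Sigma$ of length $O(1/\lambda_n)$ along which the integral of the conormal has norm at least $c/\lambda_n$. However, $\gamma_n$ bounds a disc in $\Sigma$, so by Stokes' theorem this integral equals $\pm\int_{\gamma_n}X\times dX=O(1/\lambda_n^2)$. This is absurd.
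\end{proof}

The frame of a surface satisfying \eqref{Forms} evolves according to
\begin{equation}\label{Frame}
\begin{aligned}
N_x&=2\sinh\omega\,e_x,&\qquad (e_y)_x&=\omega_ye_x,\\
N_y&=2\cosh\omega\,e_y,&\qquad (e_y)_y&=-\omega_xe_x-2\cosh\omega\,N.
\end{aligned}
\end{equation}

\begin{lemma}\label{Graphical}
$\Sigma$ is the surface of a graphical solution of \eqref{SG}.
\end{lemma}

\begin{proof}
For every regular value $t$ of $x_1$, the level set $\{x_1=t\}$ contains exactly one arc $\gamma_t$, and this arc joins the two boundary curves. By Lemma \ref{Height}, the part of $\Sigma$ between $\gamma_t$ and $\gamma_{t'}$ lies in $\{t-h\leq x_1\leq t'+h\}$. Let $K$ be a region of finite Euclidean area $|K|$ in a conformal chart. By the coarea formula and \eqref{AreaBounds}, Euclidean lengths in this chart satisfy
\begin{equation}\label{LengthArea}
\int_t^{t+L}\mathrm{length}(\gamma_{t'}\cap K)\,dt'\leq c\sqrt{|K|(L+1)}.
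\end{equation}
Applied to a Riemann map onto the unit disc, this shows that each end corresponds to a single boundary point. Thus $\Sigma$ is conformal to $\R\times[-T,T]$, with the reflection acting by $y\mapsto-y$.

Now let $K:=[n-1,n+2]\times[-T,T]$. Every arc $\gamma_t$ which meets $[n,n+1]\times[-T,T]$ has length at least $\min(1,2T)$ in $K$. By \eqref{LengthArea}, the corresponding values of $t$ span an interval of bounded length. The rectangles $[n,n+1]\times[-T,T]$ therefore have uniformly bounded area in $\Sigma$. By Lemma \ref{Curvature}, the coefficient of the Hopf differential is bounded in $L^1$ over them. This coefficient is holomorphic and is real along the boundary. By Schwarz reflection and Liouville's theorem, it is constant. It is non-zero because $\Sigma$ is not spherical.

After rescaling the coordinates, we have $\kappa_x=1\pm e^{-2\omega}$. The boundary curves are graphs over a line with curvature $\kappa_x/\sin\theta$, so $\kappa_x$ cannot be everywhere greater than $1$. This proves \eqref{Forms}. Along $y=T$, the vector $\cos\theta\,N-\sin\theta\,e_y$ equals $e_3$, and \eqref{Frame} then gives the boundary condition in \eqref{SG}. Orient $y$ so that $e_y=e_2$ along $\Gamma$. By \eqref{Frame} and Lemma \ref{Mirror}, $N_2>0$ for $y>0$.

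It remains to bound $\omega$. Lemma \ref{Curvature} bounds it below. If $\omega(p_n)\to+\infty$, then a subsequence of the surfaces $\Sigma-p_n$ converges smoothly to a complete CMC surface with an umbilic point, whose boundary, if any, meets a horizontal plane at the angle $\theta$. The Hopf differentials of the approximating surfaces have no zeros and extend across the boundary by reflection. By Hurwitz's theorem, the limit is totally umbilic. It is therefore a sphere or a spherical cap, so that $\Sigma$ is compact. This is absurd.
\end{proof}

\section{The Lax pair along the boundary}\label{Lax}

In this section and the next two, $\omega$ is a graphical solution, and we work over $\R\times[0,T]$. Denote $S:=\sinh\omega$, $C:=\cosh\omega$ and $u:=N_2$. Then $u$ solves
\begin{equation}\label{Linear}
\Delta u+4\cosh(2\omega)u=0,
\end{equation}
with $u=0$ and $u_y=2C$ along $y=0$, and with $u_y=2\cot\theta\,Cu$ along $y=T$.

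By elliptic regularity, all derivatives of $\omega$ are bounded. The translates of $(\omega,N)$ in the $x$ direction therefore have compact closure $\mathcal H$ in $C^\infty_{\mathrm{loc}}$. By the strong maximum principle and Hopf's lemma, every element of $\mathcal H$ is graphical. By compactness, there exists $c>0$ such that
\begin{equation}\label{uLower}
u\geq cy.
\end{equation}

For $s\in\C$, consider the system $\psi_x=U\psi$, $\psi_y=V\psi$, where
$$U:=\begin{pmatrix}\frac i2\omega_y&\sinh(\omega+s)\\-\sinh(\omega-s)&-\frac i2\omega_y\end{pmatrix},\qquad
V:=\begin{pmatrix}-\frac i2\omega_x&i\cosh(\omega+s)\\ i\cosh(\omega-s)&\frac i2\omega_x\end{pmatrix}.$$
Its integrability condition is the sinh-Gordon equation. For any solution $\psi$, the function $f:=\psi_1\psi_2$ satisfies
\begin{equation}\label{fDerivatives}
\begin{aligned}
f_x&=\sinh(\omega+s)\psi_2^2-\sinh(\omega-s)\psi_1^2,\\
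f_y&=i\cosh(\omega+s)\psi_2^2+i\cosh(\omega-s)\psi_1^2.
\end{aligned}
\end{equation}
Differentiating once more, we find that $f$ solves \eqref{Linear}. Denote $z:=\sinh s$ and
$$J:=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad\sigma_1:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad\sigma_3:=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
In the present setting, Sklyanin's matrix is $K:=\cosh s\,J+i\cot\theta\,\sigma_3$. Indeed,
\begin{equation}\label{UBoundary}
U|_{y=0}=S\cosh s\,J+zC\sigma_1,\qquad U|_{y=T}=SK+zC\sigma_1.
\end{equation}
Since $J$ and $K$ anticommute with $\sigma_1$, it follows that
\begin{equation}\label{Sklyanin}
JU(s)=U(-s)J\ \text{ along }y=0,\qquad KU(s)=U(-s)K\ \text{ along }y=T.
\end{equation}

Suppose now that $s>0$. Define $\rho>0$ and $\delta\in(-\pi/2,\pi/2)$ by $\rho e^{i\delta}=\cosh s-i\cot\theta$, so that $\rho^2=z^2+1/\sin^2\theta$. The unitary matrix $G:=\exp(i\delta\sigma_1/2)$ satisfies $K=\rho\,GJG^{-1}$. Along $y=T$, the substitution $\psi=G\phi$ therefore yields the real system
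\begin{equation}\label{Wall}
\phi_x=(\rho SJ+zC\sigma_1)\phi.
\end{equation}
For a real solution, the quantities $q_0:=\phi_1^2+\phi_2^2$, $q_1:=2\phi_1\phi_2$ and $q_2:=\phi_1^2-\phi_2^2$ satisfy
\begin{equation}\label{q}
q_0'=2zCq_1,\qquad q_1'=2zCq_0-2\rho Sq_2,\qquad q_2'=2\rho Sq_1.
\end{equation}

\begin{lemma}\label{Dichotomy}
For every $s>0$, the system \eqref{Wall} has independent real solutions $\phi^+$ and $\phi^-$ which decay exponentially as $x\to-\infty$ and as $x\to+\infty$ respectively. They are unique up to scalar factors. Their directions depend continuously on $s$ and on the element of $\mathcal H$, and their rates of decay are locally uniform in these data.
\end{lemma}

\begin{proof}
Along $y=T$, let $\chi$ be the angle between $e_2$ and the horizontal part of $N$. By \eqref{Frame}, we may orient it so that $\chi'=2S/\sin\theta$. By \eqref{uLower}, $\cos\chi=u/\sin\theta$ is bounded below by a positive constant. Define
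$$\Phi:=q_1\cos\chi+\frac{q_2\sin\chi}{\rho\sin\theta}.$$
This is an indefinite quadratic form in $\phi$ with $|\Phi|\leq q_0$. By \eqref{q},
$$\Phi'=2z\cos\chi\Big(Cq_0-\frac z\rho Sq_2\Big)\geq czq_0,$$
because $z<\rho$ and $C-|S|=e^{-|\omega|}$.

Take solutions with $\Phi(-n)\geq0$, normalise them at $x=0$, and pass to a limit. We obtain a non-trivial solution $\phi^+$ with $\Phi\geq0$ everywhere. For this solution, $\Phi'\geq cz\Phi$ and
$$\Phi(x)\geq cz\int_{x-1}^xq_0\geq c'q_0(x).$$
It therefore decays exponentially at $-\infty$ and grows exponentially at $+\infty$. The solution $\phi^-$ is obtained in the same way. Uniqueness follows from the constancy of the Wronskian. Continuity follows from uniqueness, since the conditions $\pm\Phi\geq0$ are closed.
\end{proof}

For fixed $s$, transport in the $y$ direction is uniformly bounded. The solutions of the Lax system which decay as $x\to-\infty$ thus form a complex line. Since $U$ is real along $y=0$, this line is spanned by a solution $\psi^+$ which is real along $y=0$, and we normalise it by $|\psi^+(0,0)|=1$. Along $y=T$, scaling $\phi^+$ suitably, we have
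\begin{equation}\label{Phase}
\psi^+=e^{i\tau/2}G\phi^+
\end{equation}
for some real constant $\tau=\tau(s)$, which we call the {\sl phase}. The number $e^{i\tau}$ is well defined, is continuous in $s$, and is unchanged by translations in $x$. By continuity, it is the same for every element of $\mathcal H$.

Henceforth $f:=\psi_1^+\psi_2^+$ and $g:=\opIm(f)$, and the $q_i$ are those of $\phi^+$.

\begin{lemma}\label{BoundaryValues}
Along $y=0$, we have $g=0$ and $g_y>0$. Along $y=T$,
\begin{equation}\label{gWall}
2g=q_1\cos\delta\sin\tau+q_0\sin\delta\cos\tau,\qquad g_y-2\cot\theta\,Cg=\ell\cos\tau,
\end{equation}
where $\ell:=\rho Cq_0-zSq_2\geq cq_0$. If $q_1$ has no zeros, then it is positive.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{fDerivatives}. For $\psi=G\phi$, we have
$$2\psi_1\psi_2=q_1\cos\delta+iq_0\sin\delta,\qquad \psi_1^2+\psi_2^2=q_0\cos\delta+iq_1\sin\delta,\qquad \psi_1^2-\psi_2^2=q_2.$$
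Substituting into \eqref{fDerivatives} and using \eqref{Phase}, we obtain $f_y-2\cot\theta\,Cf=ie^{i\tau}\ell$, and \eqref{gWall} follows. The last assertion holds because $q_0'=2zCq_1$ and the positive function $q_0$ tends to $0$ at $-\infty$.
\end{proof}

\section{The phase}\label{PhaseSection}

The asymptotic behaviour of $e^{i\tau}$ for large $s$ is a local matter. What we need is the total number of turns that it makes, and this is where the positivity of $u$ enters. Define
$$v:=\frac gu,\qquad w(x,y):=\int_{-\infty}^x(gu_y-ug_y)\,dx,\qquad F:=v+iw.$$
By \eqref{uLower}, these functions are continuous over $\R\times[0,T]$. Since $g$ and $u$ both solve \eqref{Linear},
\begin{equation}\label{CR}
w_x=-u^2v_y,\qquad w_y=u^2v_x.
\end{equation}
By Lemma \ref{BoundaryValues},
\begin{equation}\label{FBoundary}
F>0\ \text{ along }y=0,\qquad w=-\cos\tau\int_{-\infty}^xu\ell\,dx\ \text{ along }y=T.
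\end{equation}

\begin{lemma}\label{Small}
For sufficiently small $s>0$, the function $v$ is everywhere positive. Furthermore, $e^{i\tau}\to i$ as $s\to0$.
\end{lemma}

\begin{proof}
Consider first $s=0$, and let $\psi$ be any solution which is real along $y=0$. Along this line, $|\psi|$ is constant, and $\opIm(\psi_1\psi_2)$ has Cauchy data $(0,C|\psi|^2)$. By uniqueness for the Cauchy problem, $\opIm(\psi_1\psi_2)=|\psi|^2u/2$.

The functions $g$ and $g_y$ along a vertical segment are determined by $\psi^+(x,0)$ through an ordinary differential equation with bounded coefficients. Thus, as $s\to0$, the function $g/|\psi^+(x,0)|^2$ and its $y$-derivative converge uniformly to $u/2$ and $u_y/2$. By \eqref{uLower}, $v>0$ for small $s$. The second identity in \eqref{gWall} shows that $\cos\tau\to0$. The first then shows that $q_1\sin\tau>0$ along the whole boundary for small $s$. By Lemma \ref{BoundaryValues}, $q_1>0$, and so $\sin\tau\to1$.
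\end{proof}

We now take $\tau$ to be the continuous function over $(0,\infty)$ with $\tau(0^+)=\pi/2$. It is the same for every element of $\mathcal H$. By Birkhoff's theorem, the translation flow on $\mathcal H$ has a minimal set. For the rest of this section, we may therefore suppose that $(\omega,N)$ is {\sl recurrent}, that is, it is the limit of its translates along some sequence tending to $+\infty$, and also along some sequence tending to $-\infty$.

\begin{lemma}\label{NoZeros}
For every $s>0$, the function $F$ has no zeros in $\R\times[0,T]$.
\end{lemma}

\begin{proof}
By \eqref{CR}, $F$ is locally quasiregular over $\{y>0\}$. It is not constant, so its zeros are isolated and have positive index (see \cite{AIM}). By \eqref{FBoundary}, it has no zeros along $y=0$.

Suppose first that $\cos\tau\neq0$, so that $F$ maps the line $y=T$ into an open half-plane. Choose $x_0$ such that $F$ has no zeros along $x=x_0$. By recurrence and Lemma \ref{Dichotomy}, there exists $x_n\to+\infty$ such that positive multiples of $F(x_n,\cdot)$ converge uniformly to $F(x_0,\cdot)$. Consider the variation of $\arg F$ around the boundary of $[x_0,x_n]\times[0,T]$. The lower side contributes zero. The contribution of the upper side tends to zero, and so does the total contribution of the two vertical sides. The winding number thus vanishes for large $n$, and $F$ has no zeros with $x>x_0$. The same argument applies for $x<x_0$.

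If $\cos\tau=0$, then $F$ is real along $y=T$. It extends by the formula $F(x,2T-y)=\overline{F(x,y)}$ to a locally quasiregular map over $\R\times(0,2T)$, which is positive along both boundary lines. We conclude as before.
\end{proof}

\begin{lemma}\label{Asymptotics}
$\tau(s)=2T\sinh s+o(1)$ as $s\to+\infty$.
\end{lemma}

\begin{proof}
Let $\Theta(s)$ be the variation of $\arg F$ along the segment from $(0,0)$ to $(0,T)$. By Lemma \ref{NoZeros}, it is continuous in $s$. We claim that
\begin{equation}\label{Comparison}
|\Theta-(\tau-\pi/2)|<\pi\qquad\text{for all }s>0.
\end{equation}
By Lemma \ref{Small}, this holds for small $s$. It therefore suffices to show that $F(0,T)$ is never a negative multiple of $\sin\tau-i\cos\tau$. When $\cos\tau\neq0$, this follows from \eqref{FBoundary}. When $\cos\tau=0$, Lemma \ref{NoZeros} shows that $g$ has no zeros along $y=T$. By Lemma \ref{BoundaryValues}, $q_1>0$, so that $v$ has the sign of $\sin\tau$ along this line. This proves \eqref{Comparison}.

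We now compute $\Theta$ for large $s$. Write $\psi^+=(e^{\omega/2}\eta_1,e^{-\omega/2}\eta_2)$. Along every horizontal line, $\eta_x=(z\sigma_1+O(1))\eta$. The ratio $r:=(\eta_1-\eta_2)/(\eta_1+\eta_2)$ of any solution therefore satisfies $r_x=-2zr+O(1+|r|^2)$. A disc of radius $O(1/z)$ is forward invariant for this equation, so some solution remains in this disc for all $x$. That solution decays at $-\infty$, and is therefore ours. Thus $\eta_1/\eta_2=1+O(1/z)$, and \eqref{fDerivatives} gives
\begin{equation}\label{WKB}
f_x/f=2z+O(1/z),\qquad f_y/f=2iz+O(1/z).
\end{equation}
Moreover, $f>0$ along $y=0$. Along $x=0$, it follows that $f=|f|e^{it}$, where $t$ is strictly increasing in $y$, $t(0)=0$ and $t(T)=2Tz+O(1/z)$.

For $y>0$, the function $v$ has the sign of $\sin t$. Consider a point $(0,y)$ where $t=n\pi$ with $n\geq1$. Here $f$ is real and $y\geq c/z$, so that $u\geq c'/z$. By \eqref{WKB}, for $x\leq0$,
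\begin{align*}
g(x,y)&=f(0,y)\,O(|x|z^{-1}e^{zx}),\\
g_y(x,y)&=f(0,y)\big(2ze^{2zx}+O((z^{-1}+|x|)e^{zx})\big).
\end{align*}
Also, $u_x=O(y)$, so \eqref{uLower} gives $u(x,y)=u(0,y)(1+O(|x|))$. Integrating, we obtain
$$w(0,y)=-f(0,y)\big(u(0,y)(1+O(1/z))+O(z^{-3})\big).$$
For large $s$, this has the sign of $(-1)^{n+1}$. Thus, as $y$ increases, $F(0,y)$ crosses the imaginary axis exactly at these points, and always anticlockwise. In particular, $\Theta=t(T)-\pi/2$ whenever $t(T)\in\pi\mathbb Z$. For these values of $s$, \eqref{Comparison} gives $|\tau-t(T)|<\pi$.

Finally, $\delta=O(1/z)$, and $q_1/q_0$ is bounded below by a positive constant for large $s$. Since $2f=e^{i\tau}(q_1\cos\delta+iq_0\sin\delta)$ along $y=T$, the difference $\tau-t(T)$ tends to zero modulo $2\pi$. This difference is continuous in $s$, so it tends to zero.
\end{proof}

\section{The Killing field}\label{Killing}

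We return to the original solution $\omega$. Let $Y(x,s)\in\mathrm{SL}(2,\C)$ be the transport of the Lax system from $(x,0)$ to $(x,T)$. Following Sklyanin, define
$$\cT(x,s):=J^{-1}Y(x,-s)^{-1}K(s)Y(x,s).$$
This is an entire function of $s$. By \eqref{Sklyanin}, it solves the Killing field equation $\cT_x=[U,\cT]$ along $y=0$.

\begin{lemma}\label{Structure}
The trace-free part of $\cT$ has the form
$$\xi=z\cosh s\;p_0J+p_1\sigma_1+\cosh s\;p_2\sigma_3,$$
where $p_0$, $p_1$ and $p_2$ are even entire functions of $z$ satisfying
\begin{equation}\label{pODE}
p_0'=-2Cp_2,\qquad p_1'=-2(1+z^2)Sp_2,\qquad p_2'=2Sp_1-2z^2Cp_0.
\end{equation}
Here primes denote derivatives in $x$. For $|z|\geq2$,
\begin{equation}\label{Growth}
|p_0|\leq c|z|^{-1}e^{2T|\opIm z|},\qquad |p_1|\leq c|z|e^{2T|\opIm z|}.
\end{equation}
\end{lemma}

\begin{proof}
The matrix $K$ is trace-free and even in $s$, so that $\cT(-s)=J^{-1}\mathrm{Adj}(\cT(s))J$. Replacing $s$ by $s+i\pi$ conjugates $V$ and $K$ by $\sigma_3$, so that $\cT(s+i\pi)=-\sigma_3\cT(s)\sigma_3$. The coefficient of $J$ in $\xi$ is therefore odd and $i\pi$-periodic, that of $\sigma_1$ is even and $i\pi$-periodic, and that of $\sigma_3$ is even and $i\pi$-antiperiodic. This gives the stated form, and \eqref{pODE} follows from \eqref{UBoundary}.

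To prove \eqref{Growth}, choose $s$ with non-negative real part, so that $e^s=2z+O(1/z)$. After a gauge transformation by $\mathrm{diag}(e^{\pm\omega/2},e^{\mp\omega/2})$, the matrix $V(\pm s)$ becomes $iz\sigma_1+O(1)$. By Gronwall's inequality, $Y(x,\pm s)$ and their inverses are $O(e^{T|\opIm z|})$. Since $K=O(z)$, the result follows.
\end{proof}

\begin{lemma}\label{Zeros}
For $s>0$, the matrix $\cT(x,s)$ is diagonalisable with eigenvalues $\rho e^{\pm i\tau}$. In particular, $\xi$ is not identically zero, and it vanishes for all $x$ at distinct points $z_1,z_2,\ldots>0$ with $z_n=n\pi/(2T)+o(1)$.
\end{lemma}

\begin{proof}
For real $s$, we have $V(-s)=-\overline{V(s)}^t$, and so $Y(x,-s)^{-1}=\overline{Y(x,s)}^t$. Denote $Z:=G^{-1}Y(x,s)$. Since $K=\rho\,GJG^{-1}$ and $\det Z=1$,
$$\cT=\rho\,J^{-1}\overline Z^tJZ=\rho\,\overline Z^{-1}Z.$$
By \eqref{Phase}, $Z$ sends the real vector $\psi^+(x,0)$ to $e^{i\tau/2}$ times a real vector. Hence $\psi^+(x,0)$ is an eigenvector of $\cT$ with eigenvalue $\rho e^{i\tau}$. In the same way, the solution which decays at $+\infty$ provides a second, independent eigenvector. Its eigenvalue is $\rho e^{-i\tau}$, because $\det\cT=\rho^2$.

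Thus $\xi=0$ exactly when $\tau\in\pi\mathbb Z$. By Lemmas \ref{Small} and \ref{Asymptotics}, $\tau$ takes the value $n\pi$ for {\sl every} integer $n\geq1$, and it does so at a point with the stated asymptotics.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Analytic}:} Let $p$ be a non-trivial, even, entire function which vanishes at every $z_n$ and is $O(|z|^me^{2T|\opIm z|})$. The mean of $\log|p|$ over the circle of radius $R$ is at most $(4T/\pi)R+m\log R+O(1)$. By Lemma \ref{Zeros} and Stirling's formula, the zeros $\pm z_n$ contribute
$$2\sum_{z_n<R}\log(R/z_n)=\frac{4T}{\pi}R-(1+o(1))\log R$$
to Jensen's formula. Hence $p$ has at most $m+1$ further zeros. As a function of $z^2$, it has order at most $1/2$. By Hadamard's theorem, it is therefore the product of $\mathcal E(z):=\prod_n(1-z^2/z_n^2)$ with an even polynomial of degree at most $m+1$.

By \eqref{Growth} and the first equation of \eqref{pODE}, it follows that
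$$p_0=c_0(x)\mathcal E,\qquad p_1=(c_1(x)+c_3(x)z^2)\mathcal E,\qquad p_2=c_2(x)\mathcal E.$$
Comparing powers of $z$ in \eqref{pODE}, we obtain
$$c_0'=-2Cc_2,\qquad c_1'=c_3'=-2Sc_2,\qquad c_2'=2Sc_1,\qquad Sc_3=Cc_0.$$
By the last equation, $c_0=\mu S$ and $c_3=\mu C$ for some function $\mu$. The equations for $c_0'$ and $c_3'$ then show that $\mu$ is constant and that $c_2=-\mu\omega_x/2$. Moreover, $c_1-\mu C$ is constant.

If $\mu=0$, then $c_1$ is a non-zero constant, because $\xi\not\equiv0$. Thus $\omega=0$ along $y=0$. If $\mu\neq0$, the equation for $c_2'$ becomes
\begin{equation}\label{MirrorODE}
\omega_{xx}+2\sinh(2\omega)+4\beta\sinh\omega=0\qquad\text{along }y=0,
\end{equation}
for some constant $\beta$. If $\omega$ vanishes along $y=0$, then it vanishes everywhere, by uniqueness for the Cauchy problem. Otherwise, $\beta$ is real and $\omega_x^2+4S^2+8\beta C$ is equal to a constant $E$ along $y=0$. The function $a(x):=\tanh(\omega(x,0)/2)$ then satisfies \eqref{ab} with $P:=E/4-2\beta$ and $M:=E/4+2\beta$.

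Let $b$ be as in \eqref{ab}, so that $b'^2=(1-b^2)(Pb^2-M)$. In terms of $\zeta:=\tanh(\omega/2)$, the sinh-Gordon equation reads
$$(1-\zeta^2)\Delta\zeta+2\zeta|\nabla\zeta|^2+4\zeta(1+\zeta^2)=0.$$
Direct substitution shows that $\zeta=ab$ is a solution, and it has the same Cauchy data along $y=0$ as $\tanh(\omega/2)$. The two functions therefore coincide near this line, and hence everywhere by analyticity.\qed

\section{The ridges}\label{Ridges}

It remains to decide which of the solutions \eqref{Product} give ridges. Suppose that $P>0$ and denote $\Lambda:=4+P+M$. The polynomial $Mt^2-\Lambda t+P$ equals $P$ at $0$ and $-4$ at $1$. It thus has a single root $a_0^2$ in $(0,1)$, this root is simple, and $a$ oscillates periodically between $\pm a_0$. The parameters in \eqref{kl} are $l=16/(\Lambda^2-4PM)$ and $k=\Lambda l/2$. The function
$$R:=b'^2+4b^2=-Pb^4+\Lambda b^2-M$$
is positive, and the right-hand side vanishes when $b^2=a_0^{-2}$. Hence $|ab|<1$, and \eqref{Product} defines a solution over the whole plane.

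Let $\vartheta(y)$ be the continuous argument of $b'+2ib$ with $\vartheta(0)=\pi/2$. Then
\begin{equation}\label{vartheta}
\vartheta'=\frac{2(Pb^4-M)}{R},\qquad \vartheta'^2=\frac4l\big(\sin^4\vartheta-k\sin^2\vartheta+l\big).
\end{equation}
In particular, $\vartheta'=2$ whenever $\vartheta\in\pi\mathbb Z$. Thus $\vartheta$ is positive for $y>0$, and it crosses multiples of $\pi$ only upwards.

\begin{lemma}\label{Planes}
The vector $n:=\cos\vartheta\,N-\sin\vartheta\,e_y$ depends only on $y$, so that every line $y=\mathrm{const}$ is mapped into a plane orthogonal to $n$. In suitable orthonormal coordinates, $n=-\cos\alpha\,e_2+\sin\alpha\,e_3$, where
\begin{equation}\label{alpha}
\alpha(0)=0,\qquad \alpha'=\frac{2}{\sqrt l}\sin^2\vartheta.
\end{equation}
If $a'(x_0)=0$, then $\alpha'+\vartheta'=2\cosh\omega$ along $x=x_0$. Finally, if $P\neq M$, then $\vartheta'$ does not vanish so long as $\alpha\leq\pi/2$ and $\vartheta<\pi$.
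\end{lemma}

\begin{proof}
By \eqref{Product}, $\omega_y\sin\vartheta=2\sinh\omega\cos\vartheta$. Thus, by \eqref{Frame}, $n_x=0$ and
\begin{equation}\label{nPrime}
n'=(2\cosh\omega-\vartheta')(\sin\vartheta\,N+\cos\vartheta\,e_y)+\omega_x\sin\vartheta\,e_x.
\end{equation}
Along $x=x_0$, we have $\omega_x=0$ and $e_x$ is constant. The vector $n$ therefore moves in a great circle with angular velocity $\alpha'=2\cosh\omega(x_0,y)-\vartheta'$. At a zero of $a$, we have $\omega=0$ and $\omega_x^2=4Pb^2$, and \eqref{nPrime} gives
$$\alpha'^2=\frac{4(\Lambda^2-4PM)b^4}{R^2}=\frac4l\sin^4\vartheta.$$
Since $\alpha'(0)=(\Lambda-2Ma_0^2)/2>0$, \eqref{alpha} follows by analyticity.

Suppose now that $P\neq M$, so that $\vartheta'(0)=(P-M)/2\neq0$. Suppose that $\vartheta'$ first vanishes when $\vartheta=\vartheta_1\in(0,\pi)$. Then $\sin^2\vartheta_1$ is the larger root of $t^2-kt+l$, and the other root is positive. By \eqref{vartheta} and \eqref{alpha}, at this point
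\begin{equation}\label{Turning}
\alpha=\bigg|\int_{\vartheta_1}^{\pi/2}\frac{\sin^2t\,dt}{\sqrt{\sin^4t-k\sin^2t+l}}\bigg|>\bigg|\int_{\vartheta_1}^{\pi/2}\frac{\sin t\,dt}{\sqrt{\sin^2t-\sin^2\vartheta_1}}\bigg|=\frac\pi2.
\end{equation}
This completes the proof.
\end{proof}

Define $l_0(\pi/2):=1$. For $\theta\neq\pi/2$, define $l_0(\theta)$ by
$$I(2\sqrt{l_0},l_0)=\int_{\theta'}^{\pi/2}\frac{\sin^2t\,dt}{|\sin^2t-\sqrt{l_0}|}=\frac\pi2,$$
where $l_0\in(0,\sin^4\theta)$ if $\theta<\pi/2$, and $l_0\in(1,\infty)$ if $\theta>\pi/2$. The integral increases from $\pi/2-\theta'$ to $\infty$ over the first interval and decreases from $\infty$ to $0$ over the second, so $l_0$ is well defined.

\begin{lemma}\label{Parameters}
For every $l>0$, equation \eqref{Closing} has a unique solution $k$, which depends continuously on $l$. Let $(P,M)$ be the solution of \eqref{kl} for which $M-P$ has the sign of $\cos\theta$. Then $P>0$ if and only if $l<l_0(\theta)$.
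\end{lemma}

\begin{proof}
For $\theta=\pi/2$, we have $P=M=1/l-1$, and the result is clear. Otherwise, the radicand in \eqref{Closing} is positive exactly when $k$ is less than
$$k_*:=\min\{t+l/t:\ \sin^2\theta\leq t\leq1\}\leq1+l.$$
The integral $I$ is strictly increasing in $k$ and tends to $0$ as $k\to-\infty$. As $k\to k_*$, it tends to infinity if $l\geq\sin^4\theta$. If $l<\sin^4\theta$, its limit exceeds $\pi/2$ by the inequality in \eqref{Turning}. This proves the first assertion.

Suppose that $\theta<\pi/2$, so that $P<M$. By \eqref{kl}, $P>0$ if and only if $k>2\sqrt l$ and $k>2l$. Since $k<1+l$, this is equivalent to $l<1$ and $k>2\sqrt l$. This holds exactly when $l<\sin^4\theta$ and $I(2\sqrt l,l)<\pi/2$, that is, when $l<l_0$.

Suppose that $\theta>\pi/2$, so that $P>M$. We have $k>-2\sqrt l$, for otherwise the integrand in \eqref{Closing} would be less than $1$. By \eqref{kl}, $P\leq0$ if and only if $2\sqrt l\leq k\leq2l$. Since $k<1+l$, this holds exactly when $l>1$ and $I(2\sqrt l,l)\leq\pi/2$, that is, when $l\geq l_0$.
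\end{proof}

\noindent{\bf Proof of Theorem \ref{Main}:} Let $\Sigma$ be a ridge. By Lemma \ref{Graphical} and Theorem \ref{Analytic}, either $\omega\equiv0$, and $\Sigma$ is part of a cylinder, or $\omega$ is given by \eqref{Product} with $a\not\equiv0$. In the latter case, the boundary condition gives $b'(T)=2\cot\theta\,b(T)$, so that $b(T)\neq0$. The curvature of the boundary therefore has the sign of $a(x)b(T)$. The boundary curves are bounded graphs which are not straight lines, so $a$ changes sign. Hence $P>0$.

Along $x=x_0$, \eqref{Frame} and Lemma \ref{Planes} give $N_2=\sin(\alpha+\vartheta-\pi/2)$. Since $N_2>0$, it follows that $\alpha(T)+\vartheta(T)<3\pi/2$. On the other hand, $n(T)$ is normal to the wall, so that $\cos\alpha(T)=0$. Since $\alpha(T)$ and $\vartheta(T)$ are positive, we conclude that
\begin{equation}\label{EndValues}
\alpha(T)=\pi/2,\qquad \vartheta(T)=\theta.
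\end{equation}
The first of these identities is \eqref{Width}. If $P=M$, then $b\equiv1$ and $\theta=\pi/2$. Otherwise, by Lemma \ref{Planes}, $\vartheta$ is strictly monotone over $[0,T]$. Thus $M-P$ has the sign of $\cos\theta$, and \eqref{vartheta}, \eqref{alpha} and \eqref{EndValues} yield \eqref{Closing}. By Lemma \ref{Parameters}, $\Sigma$ is congruent to $\Sigma(\theta,l)$ for some $l<l_0(\theta)$. The surface determines $\omega$ up to translations and reflections of the strip, and therefore determines $l$. A period of $a$ acts by a rigid motion which preserves each of the planes of Lemma \ref{Planes}, that is, by a translation along $e_1$.

Conversely, let $l<l_0(\theta)$. By \eqref{vartheta} and \eqref{alpha}, the identities \eqref{EndValues} hold for $\Sigma(\theta,l)$. This surface is symmetric about the plane of the curve $y=0$, and the plane of the curve $y=T$ is orthogonal to that plane. Both boundary curves therefore lie in a single plane, which we take to be $\Pi$, and the contact angle is $\theta$.

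Suppose that $\theta\leq\pi/2$. Then $\vartheta'\leq0$ and $\vartheta\in[\theta,\pi/2]$ over $[0,T]$. Denote $m:=n'/\alpha'=\sin\alpha\,e_2+\cos\alpha\,e_3$ and $\varkappa:=(2\cosh\omega-\vartheta')/\alpha'$. By \eqref{nPrime}, $\varkappa\in(0,1]$ and
$$|\langle e_x,e_1\rangle|=\varkappa,\qquad \langle e_y,n\rangle=-\sin\vartheta,\qquad\langle e_y,m\rangle=\varkappa\cos\vartheta.$$
By the first identity, every curve $y=\mathrm{const}$ is a periodic graph over the $x_1$-axis. For $0\leq y_1<y<T$, denoting $\epsilon:=\alpha(y)-\alpha(y_1)\in(0,\pi/2)$, we have
$$\langle e_y,n(y_1)\rangle=-\sin\vartheta\cos\epsilon-\varkappa\cos\vartheta\sin\epsilon<0.$$
The part $\{y>y_1\}$ of the surface thus lies strictly on one side of the plane of the curve $y=y_1$. It follows that the half $\{y\geq0\}$ is embedded and that it meets the plane of symmetry only along $y=0$. Finally, $\alpha+\vartheta\in(\pi/2,\pi]$ for $0<y\leq T$, so that $\langle e_y,e_3\rangle\leq\cos(\alpha+\vartheta)<0$. The interior of the surface therefore lies strictly above $\Pi$, and $\Sigma(\theta,l)$ is a ridge.

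Suppose that $\theta>\pi/2$. As $l\to l_0$, we have $k\to2\sqrt{l_0}$, so that $P\to0$ and $\Lambda$ has a positive limit. The function $a$ then tends uniformly to $0$, and its period converges to a positive limit. By \eqref{vartheta}, the width $T$ also converges. Over one period, $\Sigma(\theta,l)$ thus converges smoothly to the cylindrical ridge with contact angle $\theta$. Being periodic, it is a ridge for all $l$ sufficiently close to $l_0$.\qed

\end{document}
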